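\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bx}{\mathbf x}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bA}{\mathbf A}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The nonlinear Treves--Tartakoff theorem]{The nonlinear Treves--Tartakoff theorem:\\ analyticity for fully nonlinear second order equations with symplectic characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

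\begin{abstract}
Let $u$ be a smooth solution of a real analytic equation $F(x,u,Du,D^2u)=0$. Suppose that the principal symbol of the linearization at $u$ is nonnegative and vanishes exactly to second order on a symplectic manifold. We prove that $u$ is real analytic. The result is local and extends to systems. The characteristic manifold may have any codimension and may depend on $u$. This answers a question of Tartakoff and Zanghirati. As consequences we obtain the analyticity asked for in Hilbert's nineteenth problem on the Heisenberg group, and the analyticity of strictly pseudoconvex hypersurfaces with analytically prescribed Levi curvature.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Previous results}
Smooth solutions of analytic elliptic equations, linear or not, are analytic (Bernstein, Petrovsky). For \emph{linear} degenerate equations the basic theorem is due to Treves \cite{Tr} and Tartakoff \cite{Ta}, with extensions by M\'etivier \cite{M1} and Sj\"ostrand \cite{Sj}. It says that an analytic operator is analytic hypoelliptic if its principal symbol vanishes exactly to second order on a symplectic manifold and it is hypoelliptic with loss of one derivative.

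Tartakoff and Zanghirati \cite[\S2]{TZ} asked whether this theorem has a quasilinear counterpart. The nonlinear results known to us are the following.
\begin{itemize}
\item Derridj and Tartakoff \cite{DT} proved \emph{global} analyticity on a compact contact manifold for scalar quasilinear sums of squares of fields $Y=H(x,u)X$, where $X$ is a frame of a fixed analytic contact distribution.
\item Tartakoff and Zanghirati \cite{TZ} proved local analyticity for the planar models $D_x^2+(x^rD_t)^2+(x^rh(x,t,u)D_t)^2$.
\item Koch, Petrosyan and Shi \cite{KPS} and Koch, R\"uland and Shi \cite{KRS} proved analyticity along the degeneracy locus for the fully nonlinear equations of Baouendi--Grushin type that arise in thin obstacle problems.
\item For degenerate Monge--Amp\`ere equations, Chen, Li and Xu \cite{CLX} proved interior Gevrey regularity in the plane. Huang and L\"u \cite{HL} proved analyticity for an equation that degenerates at the boundary.
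\end{itemize}
In all these local results the equation is elliptic outside a lower dimensional set. We know of no earlier local analyticity theorem for nonlinear equations on a contact manifold, even for $\Delta_{\mathbb H}u=f(u)$ on the Heisenberg group.

\subsection{New results}
Let $\Omega\subset\R^n$ be open, $n\ge2$. Write $J^mu(x)=(x,(\p^\gamma u(x))_{|\gamma|\le m})$. We consider smooth solutions $u:\Omega\to\R^M$ of
\begin{equation}\label{eq}
F(J^2u)=0,
\end{equation}
where $F$ takes values in $\R^{M'}$ and is real analytic near $J^2u(\Omega)$. The linearization at $u$ and its principal symbol are
\[
P=\sum a^{ij}(x)\p_i\p_j+\sum a^i(x)\p_i+a^0(x),\qquad p(x,\xi)=\sum a^{ij}(x)\xi_i\xi_j .
\]
For a scalar symbol $q(x,\xi)=\sum q^{ij}(x)\xi_i\xi_j$ with smooth real coefficients, consider the following condition.

\begin{itemize}
\item[(S)] $q\ge0$. The set $\Sigma=\{q=0\}\subset T^*\Omega\setminus0$ is empty or is a $C^\infty$ symplectic submanifold of some codimension $2\nu>0$. At each point of $\Sigma$ the kernel of the Hessian of $q$ is $T\Sigma$.
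\end{itemize}

\begin{mainthm}\label{A}
Let $u$ be a smooth solution of a scalar equation \eqref{eq}, so that $M=M'=1$. If $p$ satisfies {\rm(S)}, then $u$ is real analytic in $\Omega$.
\end{mainthm}

No structure is imposed on $F$: the hypothesis concerns only the linearization at the given solution. In particular $\Sigma$ may depend on $D^2u$, and it is not known in advance to be analytic. Theorem \ref{A} follows from a theorem on systems, which may be overdetermined.

\begin{mainthm}\label{B}
Let $u$ be a smooth solution of \eqref{eq}. Let $q$ satisfy {\rm(S)}, with coefficients that are real analytic functions of $J^mu$ for some $m$. Put $Q=\sum q^{ij}\p_i\p_j$. Suppose that each point of $\Omega$ has a neighbourhood $U$ over which $|p|\le Cq$ and
\begin{equation}\label{max}
\|Qv\|_{L^2}+\|v\|_{H^1}\le C\big(\|Pv\|_{L^2}+\|v\|_{L^2}\big),\qquad v\in C_c^\infty(U;\R^M).
\end{equation}
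Then $u$ is real analytic in $\Omega$.
\end{mainthm}

Neither of the two geometric conditions in (S) can be dropped, even for linear equations. The operators $\p_1^2+\p_2^2+x_1^2\p_3^2$ \cite{BG} and $\p_1^2+(x_1^2+x_2^2)\p_2^2$ \cite{M2} violate only the symplectic condition. The operator $\p_1^2+x_1^2\p_2^2+x_1^4\p_3^2$ \cite{O} violates only the Hessian condition. None of them is analytic hypoelliptic. We do not treat equations of order greater than two, or symbols that vanish to higher order, such as the models of \cite{TZ} with $r\ge2$.

Condition (S) holds whenever $q$ is locally comparable to $g_1^2+\dots+g_{2\nu}^2$ and the matrix of Poisson brackets $\{g_i,g_j\}$ is invertible on $\{g=0\}$. Thus it holds for $\sum X_j(x,\xi)^2$ when the $X_j$ form a frame of a contact distribution, of a quaternionic contact distribution, or of the horizontal bundle of an H-type or M\'etivier group.

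\begin{corollary}\label{c1}
Let $X_1,\dots,X_k$ be real analytic real vector fields such that $\sum X_j(x,\xi)^2$ satisfies {\rm(S)}. Let $u:\Omega\to\R^M$ be a smooth solution of an analytic system of $M$ equations
\[
F\big(x,u,(X_iu),(X_iX_ju)\big)=0 .
\]
Suppose that, along $u$, the matrices $F^{ij}=\p F/\p(X_iX_ju)$ satisfy $\sum F^{ij}w_j\cdot w_i>0$ for all $w\in(\R^M)^k\setminus0$. Then $u$ is real analytic.
\end{corollary}

This is a local and fully nonlinear form of the theorem of \cite{DT}, and it covers systems, which are singled out there as the more interesting problem. On analytic manifolds of the above types it applies to smooth positive solutions of the CR and quaternionic contact Yamabe equations. It also applies to smooth subelliptic harmonic maps into analytic targets.

\begin{corollary}[Hilbert's nineteenth problem on the Heisenberg group]\label{c2}
Let $f:\R^{2k}\to\R$ be real analytic, with $cI\le D^2f\le CI$ for some $c,C>0$. On an open subset of the Heisenberg group $\mathbb H^k$, every local minimizer of $\int f(\nabla_{\mathbb H}u)$ in the horizontal Sobolev space $W^{1,2}_{\rm loc}$ is real analytic.
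\end{corollary}

In the next two corollaries $\Sigma$ depends on the solution. The $j$-th Levi curvature of a hypersurface $\{\varrho=0\}\subset\C^{k+1}$ is, up to a constant, the $j$-th elementary symmetric function of the eigenvalues of $\p\bar\p\varrho/|\p\varrho|$ on the complex tangent space.

\begin{corollary}\label{c3}
Let $1\le j\le k$. A smooth strictly pseudoconvex hypersurface in $\C^{k+1}$ is real analytic if its $j$-th Levi curvature is a real analytic function of the position and the unit normal. In particular this holds if the curvature is constant.
\end{corollary}

For Levi curvature equations the best regularity known to us was $C^\infty$. See Citti \cite{Ci}, Citti, Lanconelli and Montanari \cite{CLM}, and Montanari and Lascialfari \cite{ML}.

\begin{corollary}\label{c4}
Let $\varphi$ and $g>0$ be real analytic, with $d\varphi\ne0$ on $\{\varphi=0\}$. Let $u$ be a smooth convex solution of $\det D^2u=\varphi^2g$. If $D^2u$ is positive definite on the tangent spaces of $\{\varphi=0\}$, then $u$ is real analytic.
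\end{corollary}

\subsection{Method}
We build from $u$ a Hamiltonian $G(x,\xi)$ that is convex in $\xi$, vanishes to infinite order at the boundary of a ball, and has a flow preserving $\Sigma$. We then prove that the Taylor series of the flow, and of $u$ along the flow, converge. Since $G$ depends on $u$, the two series are estimated together.

Deforming along a Hamilton field tangent to $\Sigma$ is Sj\"ostrand's idea in the linear theory \cite{Sj}, and Tartakoff's localized powers of $T$ \cite{Ta} serve a similar purpose. Composing with a family of diffeomorphisms is a familiar way to prove analyticity in nonlinear problems; see for example \cite{KRS}. Here the Hamilton field acts as a derivation on functions on the cosphere bundle. It is therefore both microlocal and compatible with nonlinear operations. Convexity enters through a variant of Pestov's identity from integral geometry \cite{Sh}.

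The proof does not use the linear theorem. Apart from calculus and Sobolev inequalities, Theorem \ref{B} needs only the FBI criterion for analyticity. It is proved in Sections \ref{s2}--\ref{s6}. The other results are deduced in Section \ref{s7}.

\section{The Hamiltonian}\label{s2}

After a translation and a dilation, we may assume that the hypotheses of Theorem \ref{B} hold with $U$ a neighbourhood of the closed ball $\overline{B_2}$. We must prove analyticity near $0$. Put
\[
B=B_1,\qquad N=B\times S^{n-1},\qquad \rho=1-|x|^2,\qquad \chi=e^{-1/\rho}.
\]
Positive constants $c,C$ may depend on $u,F,q$. We often use that $\chi^a\rho^{-C}$ is bounded when $a>0$.

By (S), $q\ge c\min(1,\operatorname{dist}(\cdot,\Sigma))^2$ on $\overline N$. Hence, for $g\in C^2(B_2\times S^{n-1})$, Taylor's formula gives on $N$
\begin{equation}\label{van}
\begin{aligned}
|g|&\le C\|g\|_{C^1}\sqrt q&&\text{if $g$ vanishes on }\Sigma,\\
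|g|&\le C\|g\|_{C^2}\,q&&\text{if $g$ and $dg$ vanish on }\Sigma .
\end{aligned}
\end{equation}
Since $|p|\le Cq$, both $p$ and $dp$ vanish on $\Sigma$.

A smooth function on $N$ or on $B\times(\R^n\setminus0)$ is \emph{tempered} if each of its derivatives is $O(\rho^{-C})$ on $N$, with $C$ depending on the derivative. If $a>0$, then $\chi^a$ times a tempered function on $N$ extends smoothly by zero to $|x|\ge1$.

Let $y_m(x,\xi)=(\xi,J^mu(x))$. A smooth function $f$ on $B\times(\R^n\setminus0)$ is \emph{admissible of order $m$} if $f=\Psi\circ y_m$ near $N$, where, for some $c$ and $C$, the function $\Psi$ is holomorphic on the union of the complex balls
\[
\{z:|z-y_m(x,\xi)|<c\rho(x)^C\},\qquad (x,\xi)\in N,
\]
and $|\Psi|\le C\rho(x)^{-C}$ on each of them. These functions form an algebra. Shrinking the balls and using Cauchy's estimates shows two further facts. A first derivative of $f$ is admissible of order $m+1$, so that $f$ is tempered. If $f$ is positive and $f\ge c\rho^C$ on $N$, then every real power of $f$ is admissible of order $m$.

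We write $H_g=g_\xi\cdot\p_x-g_x\cdot\p_\xi$.

\begin{lemma}\label{G}
There is a function $G=\chi G_0$, homogeneous of degree one in $\xi$, such that:
\begin{enumerate}
\item $G_0$ is admissible, and $G_0\ge c$ on $N$;
\item $H_G$ is tangent to $\Sigma$;
\item $G_{\xi\xi}\theta\cdot\theta\ge c\chi\rho^6|\theta|^2$ for $(x,\xi)\in N$ and $\theta\perp\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Sigma$ is empty, take $G_0=|\xi|$. Assume that it is not.

\emph{Tangency.} Let $f=(q_\xi,q_x/|\xi|)$. It has $2n$ components and is homogeneous of degree one. On $\Sigma$ we have $f=0$ and $\ker df=T\Sigma$. Define an antisymmetric matrix $S$, functions $e_j\ge0$ and a vector $b$ by
\[
S_{jk}=H_{f_k}f_j,\qquad \det(\lambda-S)=\sum_j e_j\lambda^{2n-2j},\qquad b=\chi^{-2}H_{\chi^2|\xi|^2}f .
\]
At a point of $\Sigma$ the vectors $H_{f_k}$ span the symplectic orthogonal of $T\Sigma$, which is a complement of $T\Sigma$. So there $S$ and $df$ have the same range. This range has dimension $2\nu$ and contains $b$. Since $S$ is diagonalizable over $\C$, it follows that $e_\nu>0$ and $\sum_{j\le\nu}e_jS^{2\nu-2j}b=0$ on $\Sigma$. Therefore
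\[
w=\big(e_\nu+|\xi|^{2\nu-2}q\big)^{-1}\sum_{j<\nu}e_jS^{2\nu-2j-1}b
\]
has an everywhere positive denominator and satisfies $Sw=-b$ on $\Sigma$.

Put $h=\rho^2\,w\cdot f$. It is homogeneous of degree two and vanishes on $\Sigma$. Because $\rho^2\,d\chi/\chi=d\rho$, it is an analytic function of $\xi\neq0$ and of a jet of $u$ over all of $B_2$. The Hamilton field of
\[
g=\chi^2(|\xi|^2+\rho^{-2}h)
\]
is tangent to $\Sigma$, since $H_gf=\chi^2(b+Sw)=0$ there.

\emph{Convexity.} With a large constant $\Lambda_0\geq1$, set
\[
\Lambda=\Lambda_0\rho^{-12},\qquad E=|\xi|^2+\Lambda q,\qquad \Gamma=E+\rho^{-2}\frac{|\xi|^2h}{E}.
\]
The difference $\chi^2\Gamma-g=\chi^2\Lambda q\,(1-\rho^{-2}h/E)$ vanishes to second order on $\Sigma$. So $H_{\chi^2\Gamma}$ is tangent to $\Sigma$.

Fix $(x,\xi)\in N$ and suppress $x$. Let $E(\theta)=1$, so that $|\theta|\le1$ and $q(\theta)\le1/\Lambda$. Put
\[
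\phi(\tau)=|\xi+\tau\theta|^2h(\xi+\tau\theta),\qquad \kappa=(E(\xi)/\Lambda)^{1/2}\le C .
\]
In this paragraph the constants do not depend on $\Lambda_0$. By \eqref{van}, and since $\sqrt q$ is a seminorm in $\xi$, we have $|\phi|\le C\kappa$ for $|\tau|\le\frac12$. Also $|\phi'''|\le C$ there. Interpolation gives $|\phi^{(j)}(0)|\le C\kappa^{1/3}$ for $0\le j\le2$. At $\tau=0$ the function $E(\xi+\tau\theta)$ is at least $1$, its first derivative is at most $2\sqrt{E(\xi)}$ in modulus, and its second derivative is $2$. So its reciprocal has derivatives of order $\le2$ bounded by $C/E(\xi)$. Hence at $\xi$
\[
|\Gamma-E|+|\p_\theta^2(\Gamma-E)|\le C\rho^{-2}\kappa^{1/3}/E\le C\Lambda_0^{-1/6}.
\]
Fix $\Lambda_0$ so that the right side is at most $\frac12$.

On $N$ we now have $\frac12\le\Gamma\le C\rho^{-12}$ and $\Gamma_{\xi\xi}\theta\cdot\theta\ge E(\theta)\ge|\theta|^2$ for all $\theta$. Take $G_0=\sqrt\Gamma$. Then (1) and (2) hold. Given $\theta\perp\xi$, choose $\theta_1\in\theta+\R\xi$ with $\p_\xi G_0\cdot\theta_1=0$. Since $(G_0)_{\xi\xi}\xi=0$,
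\[
(G_0)_{\xi\xi}\theta\cdot\theta=(G_0)_{\xi\xi}\theta_1\cdot\theta_1=\frac{\Gamma_{\xi\xi}\theta_1\cdot\theta_1}{2G_0}\ge c\rho^6|\theta|^2 .\qedhere
\]
\end{proof}

Let $V=H_G$. It extends smoothly by zero to $|x|\ge1$. Its flow $\Phi_t$ commutes with dilations in $\xi$, and it preserves the set $\{|x|<1\}$, the manifold $\Sigma$ and the form $\xi\cdot dx$. If $f$ is tempered, then $V^kf$ is $\chi^k$ times a tempered function.

\section{Two integral inequalities}\label{s3}

The first is a form of the classical acute angle inequality of Ladyzhenskaya and Sobolevskii. For a quadratic symbol $g=\sum g^{ij}(x)\zeta_i\zeta_j$ we write $g(x,\p)=\sum g^{ij}\p_i\p_j$.

\begin{lemma}\label{comp}
Let $g,g'$ be real quadratic symbols with $|g|\le g'$, whose coefficients have $C^2(\overline B)$ norms at most $\mu$. If $f\in C^\infty(\R^n)$ is real and supported in $\overline B$, then
\[
\|g(x,\p)f\|_{L^2}\le\|g'(x,\p)f\|_{L^2}+C_n\mu\|\nabla f\|_{L^2}.
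\]
\end{lemma}

\begin{proof}
Let $\alpha=g'-g\ge0$ and $\beta=g'+g\ge0$. With subscripts denoting derivatives and repeated indices summed,
\[
\|g'(x,\p)f\|_{L^2}^2-\|g(x,\p)f\|_{L^2}^2=\int\alpha^{ij}\beta^{kl}f_{ij}f_{kl}.
\]
We have $\alpha^{ij}\beta^{kl}f_{ik}f_{jl}\ge0$. Moreover
\begin{gather*}
f_{ij}f_{kl}-f_{ik}f_{jl}=\p_j(f_if_{kl})-\p_k(f_if_{jl}),\\
2f_if_{kl}=\p_k(f_if_l)+\p_l(f_if_k)-\p_i(f_kf_l).
\end{gather*}
Two integrations by parts show that the integral is at least $-C_n\mu^2\|\nabla f\|_{L^2}^2$.
\end{proof}

From now on $\|\cdot\|$ is the norm of $L^2(N)$. We identify functions on $N$ with functions homogeneous of degree zero in $\xi$. In this way $V$ and
\[
Z_i=|\xi|\p_{\xi_i},\qquad Y_i=\p_{x_i}-\frac{\xi_i}{|\xi|^2}\,\xi\cdot\p_x
\]
are vector fields on $N$. We write $\nabla=(\p_x,Z)$ and $Y^2=(Y_iY_j)_{i,j}$. On $N$ put $A=G_{\xi\xi}$. Euler's identities give $A\xi=0$ and
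\[
V=G\,\xi\cdot\p_x+G_\xi\cdot Y-G_x\cdot Z .
\]
Consequently
\begin{equation}\label{frame}
|\nabla g|\le C\rho^{-C}\big(|Yg|+|Zg|+\chi^{-1}|Vg|\big),\qquad
\big|[Z,V]g-AYg\big|\le C\chi\rho^{-C}|Zg| .
\end{equation}
For an integer $k\ge1$ define
\[
R_kf=k^{-1}ZVf-AYf,\qquad
E_k(f)=\|\chi^{3/2}Y^2f\|+k^{-1/2}\|\chi^{5/4}\nabla Yf\|+\|\nabla f\| .
\]

\begin{lemma}\label{pestov}
For real $f\in C^\infty(\overline N)$, with $C$ independent of $k$ and $f$,
\[
E_k(f)\le C\big(k^{-1}\|\nabla Vf\|+\|\nabla f\|+k^{-1/2}\|\chi\nabla Zf\|+k^{-1/2}\|\nabla R_kf\|+\|YR_kf\|\big).
\]
\end{lemma}

\begin{proof}
For real $g\in C^\infty(\overline N)$ the product rule gives
\begin{align*}
2(Z_iVg)(Y_ig)={}&([Z_i,V]g)(Y_ig)-(Vg)([Z_i,Y_i]g)-(Z_ig)([V,Y_i]g)\\
&+Z_i(Vg\,Y_ig)+V(Z_ig\,Y_ig)-Y_i(Vg\,Z_ig).
\end{align*}
Let $a\in\{\frac54,\frac32\}$, $\omega=\chi^{2a-9/8}$ and $W=|Vg|+\chi|Zg|$. Multiply the identity by $\omega$, sum over $i$, and integrate over $N$. Integrate the last three terms by parts; there are no boundary terms. By \eqref{frame},
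\[
\Big|\int\omega\,(2ZVg-AYg)\cdot Yg\Big|\le C\int\omega\rho^{-C}W|\nabla g|\le C\int\omega\rho^{-C}W\big(|Yg|+\chi^{-1}W\big).
\]
Now $2ZVg-AYg=(2k-1)AYg+2kR_kg$, and $Yg\perp\xi$. Lemma \ref{G}(3) and Young's inequality give
\[
k\int\omega\chi\rho^6|Yg|^2\le C\int\omega\chi^{-1}\rho^{-C}\big(W^2+k|R_kg|^2\big).
\]
Absorbing the powers of $\rho$ into $\chi^{1/8}$ on each side, we obtain
\begin{equation}\label{first}
\|\chi^aYg\|\le C\big(k^{-1/2}\|\chi^{a-9/8}Vg\|+k^{-1/2}\|\chi^{a-1/8}Zg\|+\|\chi^{a-9/8}R_kg\|\big).
\end{equation}

Let $D$ be one of the fields $\p_{x_j},Z_j,Y_j$. Then
\[
R_kD=DR_k+k^{-1}\big(Z[V,D]+[Z,D]V\big)-[AY,D].
\]
The coefficients of the vector field $[V,D]$ are $\chi$ times tempered functions. Hence
\begin{equation}\label{RD}
\chi^{1/8}|R_kDf|\le|DR_kf|+Ck^{-1}\big(|\nabla Vf|+\chi|\nabla Zf|\big)+C|\nabla f| .
\end{equation}
Apply \eqref{first} with $a=\frac54$ to the components $g$ of $\nabla f$. With \eqref{RD} this gives
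\[
\|\chi^{5/4}\nabla Yf\|\le C\big(k^{-1/2}\|\nabla Vf\|+\|\chi\nabla Zf\|+\|\nabla R_kf\|+\|\nabla f\|\big).
\]
Next apply \eqref{first} with $a=\frac32$ to $g=Y_jf$. Since $\chi^{3/8}|Vg|+\chi^{11/8}|Zg|\le C\chi^{5/4}|\nabla g|$, we get
\begin{align*}
\|\chi^{3/2}Y^2f\|\le C\big(&k^{-1/2}\|\chi^{5/4}\nabla Yf\|+k^{-1}\|\nabla Vf\|\\
&+k^{-1}\|\chi\nabla Zf\|+\|YR_kf\|+\|\nabla f\|\big).
\end{align*}
The last two inequalities imply the lemma.
\end{proof}

\section{Taylor series along the flow}\label{s4}

\subsection{Set-up}
Fix $m\ge3$ such that $G_0$ is admissible of order $m$. Put
\[
y=y_{m+2},\qquad s=n+3,\qquad r=m+2s+3 .
\]
Since $\dim N=2n-1$, we have $H^{s-1}(N)\subset C^2(\overline N)$ and $H^{s-2}(N)\subset C^1(\overline N)$.

For a smooth function $f$ on $B\times(\R^n\setminus0)$ define the formal power series
\[
\T f=\sum_{k\ge0}\frac{t^k}{k!}\,(V^kf)|_N .
\]
This is the Taylor series in $t$ of $(f\circ\Phi_t)|_N$. So $\T$ respects products and compositions, and $\p_t\T f=\T Vf$. Differential operators on $N$ act on series coefficientwise.

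For an integer $K\ge1$ and $0<\eps\le1$, define the seminorms
\[
\Big\|\sum_kt^ka_k\Big\|_j=\sum_{k=0}^K\eps^k\|a_k\|_{H^j(N)} .
\]
\emph{All constants below are independent of $K$ and $\eps$.} Sobolev multiplication and integration in $t$ give
\begin{gather}
\|\ba\bb\|_j\le C\|\ba\|_i\|\bb\|_j\qquad(0\le j\le i,\quad s-2\le i\le s),\label{alg}\\
\|\chi^{-a}(\ba-\ba|_{t=0})\|_j\le\eps\|\chi^{-a}\p_t\ba\|_j .\label{int}
\end{gather}
The quantity to be bounded is
\[
\Theta_K(\eps)=\|\chi^{-1/2}(\T y-y)\|_s+\sum_{|\gamma|\le r}\|\T\p^\gamma u-\p^\gamma u\|_0 .
\]
It is a polynomial in $\eps$ with finite nonnegative coefficients and no constant term.

\begin{proposition}\label{boot}
There are $\sigma,\eps_0,C_0>0$ such that, for all $K$ and all $\eps\le\eps_0$,
\[
\Theta_K(\eps)\le\sigma\quad\Longrightarrow\quad\Theta_K(\eps)\le C_0\eps .
\]
\end{proposition}

The proof ends in Section \ref{closing}. Until then we assume that $\Theta_K(\eps)\le\sigma$, with $\sigma\le1$ chosen in Lemma \ref{compose}, and that $\eps$ is sufficiently small.

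We shall need the differentiated equation. Let $P^{(l)}=\sum(\p_la^{ij})\p_i\p_j$, and let $1_l$ be the $l$-th unit multi-index. Applying $\p^\gamma$ to \eqref{eq} gives
\begin{equation}\label{prolong}
P\p^\gamma u=g_\gamma\quad(|\gamma|=r-1),\qquad
P\p^\gamma u=g_\gamma-\sum_l\gamma_lP^{(l)}\p^{\gamma-1_l}u\quad(|\gamma|=r).
\end{equation}
Here each component of $g_\gamma$ is a finite sum of terms
\begin{equation}\label{terms}
\Psi(J^2u)\prod_i\p^{\beta_i}u_{j_i},\qquad 3\le|\beta_i|\le r,\qquad\sum_i(|\beta_i|-2)\le r,
\end{equation}
with $\Psi$ analytic and $u_{j_i}$ components of $u$. Indeed, when $|\gamma|=r$, the chain rule produces a derivative of $u$ of order greater than $r$ in only two ways. Either all of $\p^\gamma$ falls on one entry of $Du$ or $D^2u$, which contributes to $P\p^\gamma u$. Or all but one of the derivatives fall on one entry of $D^2u$, which gives the terms with $P^{(l)}$.

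Let $\mathcal L$ be the finite list consisting of the coordinates $x_i$ and $\xi_i$, the entries of the coefficients of $P$ and of the $P^{(l)}$, and the functions $\Psi(J^2u)$ in \eqref{terms}. All of them are smooth up to $|x|=1$ and admissible of order $m$.

\subsection{The coefficients and the flow}

\begin{lemma}\label{compose}
If $\sigma$ is small enough, then for $f\in\mathcal L$
\begin{gather*}
\|\chi^{-3/4}\T Vf\|_s\le C,\qquad\|\chi^{-3/4}(\T f-f)\|_s\le C\eps,\\
\|\chi^{-7/4}(\T f-f-tVf)\|_s\le C\eps^2 .
\end{gather*}
\end{lemma}

\begin{proof}
For $j=1,2$, the function $V^jf$ is $\chi^j$ times an admissible function of order $m+2$. On a complex ball of radius $c\rho(x)^2$ about $x$, the holomorphic extension of $1/\rho$ varies by at most $1$. So $V^jf=\Psi(y)$, where $\Psi$ is holomorphic and bounded by $C\chi^j\rho^{-C}$ on the ball of radius $c\rho^C$ about $y(x,\xi)$. As formal series,
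\[
\chi^{1/4-j}\T V^jf=\sum_\alpha\psi_\alpha\big(\chi^{-1/2}(\T y-y)\big)^\alpha,\qquad
\psi_\alpha=\chi^{1/4-j+|\alpha|/2}\,\frac{(\p^\alpha\Psi)(y)}{\alpha!}.
\]
By Cauchy's estimates, the derivatives of $\psi_\alpha$ of order at most $s$ are bounded by
\[
C(1+|\alpha|)^s\chi^{1/4}\rho^{-C}\big(C\chi^{1/2}\rho^{-C}\big)^{|\alpha|}\le C_1^{|\alpha|+1}.
\]
By \eqref{alg}, $\|\chi^{1/4-j}\T V^jf\|_s\le C\sum_\alpha(C\sigma)^{|\alpha|}$. We fix $\sigma$ so that this sum converges. The case $j=1$ is the first estimate, and the other two follow from \eqref{int}.
\end{proof}

Call a series $\ba=\sum t^la_l$ \emph{controlled} if $a_0\in C^\infty(\overline N)$, each $\chi^{-l}a_l$ is tempered, and
\[
\|\chi^{-3/2}(\ba-a_0-ta_1)\|_{s-1}\le C\eps^2 .
\]
Then $\|\chi^{-3/4}(\ba-a_0)\|_{s-1}\le C\eps$. Sums of controlled series are controlled. So are products, by \eqref{alg} and the identity
\[
\ba\bb=a_0\bb+\ba b_0-a_0b_0+(\ba-a_0)(\bb-b_0).
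\]
By the Neumann series, so is the inverse of a controlled matrix with constant term $I$. By Lemma \ref{compose}, $\T f$ and $\nabla\T f$ are controlled for $f\in\mathcal L$.

Put $\bx=\T x$ and $\bxi=\T\xi$. Define the matrices
\[
\bJ=(\p_{x_i}\bx_j)_{i,j},\qquad \bA=(Z_i\bx_j)_{i,j}\,\bJ^{-1}=\sum_{l\ge1}t^lA_l .
\]
Then $\bJ^{-1}$ and $\bA$ are controlled. Since $\bx=x+tG_\xi+\cdots$, we have $A_1=A$. The flow preserves $\xi\cdot dx$, that is, $\bxi\cdot d\bx=\xi\cdot dx$. Comparing the $x$ and $\xi$ components gives
\begin{equation}\label{contact}
\bJ^{-1}\xi=\bxi,\qquad\bA\xi=0 .
\end{equation}

Let $v\in C^\infty(\overline B)$ be a function of $x$ alone. The chain rule gives
\begin{equation}\label{chain}
\nabla\T v=\sum_j(\nabla\bx_j)\,\T\p_jv .
\end{equation}
Together with \eqref{contact}, this yields
\begin{equation}\label{lift}
\T\p_xv=\bJ^{-1}\p_x\T v,\qquad Z\T v=\bA\,\p_x\T v=\bA\,Y\T v .
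\end{equation}
Since $\|\nabla\bx\|_{s-1}+\|\bJ^{-1}\|_{s-1}\le C$, we also obtain
\begin{equation}\label{transfer}
\|\T\p_xv\|_0\le C\|\T v\|_1,\qquad\|\T v\|_j\le C\sum_{|\beta|\le j}\|\T\p^\beta v\|_0\quad(0\le j\le s).
\end{equation}
The second inequality follows from \eqref{chain} and \eqref{alg} by induction on $j$.

\section{The linear estimate}\label{s5}

In this section $v\in C^\infty(\overline B;\R^M)$ is arbitrary, and the constants do not depend on $v$. Write $\T v=\sum t^kv_k$. For $k\ge1$, the function $v_k$ extends smoothly by zero to $|x|\ge1$.

The first lemma uses the convexity of $G$, but not the operator $P$.

\begin{lemma}\label{YY}
$\displaystyle \eps\sum_{j=0}^{K-1}\eps^j\|\chi^{3/2}Y^2v_j\|\le C\|\T v\|_1$.
\end{lemma}

\begin{proof}
By the definition of $v_k$ and by \eqref{lift},
\[
Vv_{k-1}=kv_k,\qquad Zv_k=\sum_{l=1}^kA_lYv_{k-l},\qquad R_kv_{k-1}=\sum_{l=2}^kA_lYv_{k-l}.
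\]
Put $\beta_1=\eps\|\chi^{-1/2}A\|_{C^1}$ and $\beta_l=\eps^l\|\chi^{-3/2}A_l\|_{C^1}$ for $l\ge2$. Since $\bA$ is controlled, $\beta_1\le C\eps$ and $\sum_{l=2}^K\beta_l\le C\eps^2$. For every $g$ the product rule gives
\begin{align*}
\eps^lk^{-1/2}\|\chi\nabla(A_lYg)\|&\le C\beta_lE_k(g)&&(l\ge1),\\
\eps^l\big(k^{-1/2}\|\nabla(A_lYg)\|+\|Y(A_lYg)\|\big)&\le C\beta_lE_k(g)&&(l\ge2).
\end{align*}
Let $z_j=\eps^jE_{j+1}(v_j)$. Apply Lemma \ref{pestov} to the components of $v_{k-1}$, and use that $E_k$ decreases with $k$. We get
\[
z_{k-1}\le C\Big(\eps^{k-1}\|\nabla v_k\|+\eps^{k-1}\|\nabla v_{k-1}\|+\sum_{l=1}^{k-1}\beta_lz_{k-1-l}+\eps^{-1}\sum_{l=2}^k\beta_lz_{k-l}\Big).
\]
Summing over $1\le k\le K$ gives
\[
\sum_{j<K}z_j\le C\eps^{-1}\|\T v\|_1+C\eps\sum_{j<K}z_j .
\]
For small $\eps$ the last term is absorbed.
\end{proof}

By \eqref{lift}, $\T(Pv)=\mathbf P\,\T v$, where
\[
\mathbf P=\sum(\T a^{ij})\mathbf D_i\mathbf D_j+\sum(\T a^i)\mathbf D_i+\T a^0=\sum_{l\ge0}t^lP_l,\qquad\mathbf D=\bJ^{-1}\p_x .
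\]
Each $P_l$ is a differential operator in $x$ alone, with parameter $\xi\in S^{n-1}$, and $P_0=P$. The coefficients of $\mathbf P-P$ have $\|\cdot\|_{s-2}$ seminorm $O(\eps)$. Let $p_l(x,\xi;\zeta)$ be the symbol of the second order part of $P_l$. Then
\begin{equation}\label{symb}
\sum_lt^lp_l(x,\xi;\zeta)=p(\bx,\bJ^{-1}\zeta),
\end{equation}
and this quadratic form in $\zeta$ has controlled coefficients. Put
\[
\zeta'=\zeta-(\xi\cdot\zeta)\xi,\qquad q_\eps=q(x,\zeta)+\eps\chi^{3/2}|\zeta'|^2 .
\]
Thus $q_\eps(x,\p)=Q+\eps\chi^{3/2}\sum Y_i^2$.

The second lemma uses that the flow preserves $\Sigma$.

\begin{lemma}\label{symbol}
There are numbers $\delta_l\ge0$ with $\sum_{l=1}^K\delta_l\le C\eps^{1/2}$ and the following properties for $1\le l\le K$. First, $\eps^l|p_l|\le\delta_lq_\eps$. Second, $\delta_l$ bounds the $C^2$ norms of the coefficients of $\eps^lp_l$ and the supremum norms of the lower order coefficients of $\eps^lP_l$.
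\end{lemma}

\begin{proof}
By Sobolev embedding, the norms in the second property have sum $O(\eps)$ over $l$. So it suffices to arrange the first property. Since $p_l$ is quadratic in $\zeta$, we may assume $|\zeta|=1$ and $\zeta=\tau\xi+\zeta'$ with $\tau\ge0$. Then $|\zeta-\xi|\le\sqrt2\,|\zeta'|$.

\emph{The case $l\ge2$.} Let $\mu_l$ be the $C^2(N)$ norm of the coefficients of $\chi^{-3/2}p_l$. Then $\sum_{l=2}^K\eps^l\mu_l\le C\eps^2$. By \eqref{contact} and \eqref{symb},
\[
\sum_lt^lp_l(x,\xi;\xi)=\T p,\qquad\sum_lt^l(\p_\zeta p_l)(x,\xi;\xi)=(\bJ^{-1})^{\mathsf T}\,\T p_\xi .
\]
Since $\Phi_t$ preserves $\Sigma$, the coefficients of the first series vanish to second order on $\Sigma$, and those of the second vanish on $\Sigma$. Multiply them by $\chi^{-3/2}$, extend them by zero, and apply \eqref{van}. Expanding the quadratic form $p_l$ at $\tau\xi+\zeta'$ gives
\[
|p_l|\le C\mu_l\chi^{3/2}\big(\tau\sqrt{q(x,\xi)}+|\zeta'|\big)^2\le C\mu_l\chi^{3/2}\big(q(x,\zeta)+|\zeta'|^2\big)\le C\mu_l\eps^{-1}q_\eps .
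\]
Here we used $\tau\sqrt{q(x,\xi)}\le\sqrt{q(x,\zeta)}+C|\zeta'|$. The resulting contributions $C\eps^{l-1}\mu_l$ to $\delta_l$ have sum $O(\eps)$.

\emph{The case $l=1$.} From \eqref{symb} and Euler's identity,
\begin{align*}
p_1(x,\xi;\zeta)&=p_x(x,\zeta)\cdot G_\xi(x,\xi)-p_\xi(x,\zeta)\cdot G_{x\xi}(x,\xi)\zeta,\\
(Vp)(x,\zeta)&=p_x(x,\zeta)\cdot G_\xi(x,\zeta)-p_\xi(x,\zeta)\cdot G_{x\xi}(x,\zeta)\zeta .
\end{align*}
By \eqref{van}, $|dp|\le C\sqrt q$ on $N$. So the two lines differ by at most $C\chi^{3/4}\sqrt{q(x,\zeta)}\,|\zeta'|$. The smooth function $Vp$ vanishes to second order on $\Sigma$, so $|Vp|\le Cq$. Therefore
\[
\eps|p_1|\le C\eps\big(q(x,\zeta)+\chi^{3/4}\sqrt{q(x,\zeta)}\,|\zeta'|\big)\le C\eps^{1/2}q_\eps .\qedhere
\]
\end{proof}

\begin{proposition}\label{linear}
Put $\mathcal N(v)=\|Q\T v\|_0+\|\T v\|_1$. Then
\[
\mathcal N(v)\le C\big(\|\T Pv\|_0+\|\T v\|_0+\|v\|_{H^2(B)}\big).
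\]
\end{proposition}

\begin{proof}
Let $1\le j,l\le K$. For each fixed $\xi$ apply Lemma \ref{comp} to the entries of $\eps^lp_l$, with $g'=\delta_lq_\eps$. After integration in $\xi$,
\[
\eps^l\|P_lv_j\|\le C\delta_l\big(\|Qv_j\|+\eps\|\chi^{3/2}Y^2v_j\|+\|v_j\|_{H^1(N)}\big).
\]
For $j=0$ we use $\eps^l\|P_lv_0\|\le C\delta_l\|v\|_{H^2(B)}$. Lemmas \ref{YY} and \ref{symbol} now give
\begin{equation}\label{errors}
\sum_{k=1}^K\eps^k\sum_{l=1}^k\|P_lv_{k-l}\|\le C\eps^{1/2}\big(\mathcal N(v)+\|v\|_{H^2(B)}\big).
\end{equation}
The coefficient of $t^k$ in $\T Pv$ is $Pv_k+\sum_{l=1}^kP_lv_{k-l}$. For $k\ge1$ apply \eqref{max} to $v_k(\cdot,\xi)$ and integrate in $\xi$. Multiply by $\eps^k$ and sum. By \eqref{errors},
\[
\|Q\T v\|_0+\|\p_x\T v\|_0\le C\big(\|\T Pv\|_0+\|\T v\|_0+\|v\|_{H^2(B)}\big)+C\eps^{1/2}\mathcal N(v).
\]
Finally $\|Z\T v\|_0\le C\|\p_x\T v\|_0$ by \eqref{lift}. Since $\mathcal N(v)$ is finite, the last term can be absorbed for small $\eps$.
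\end{proof}

\section{Proof of Theorem \ref{B}}\label{s6}

\subsection{Proof of Proposition \ref{boot}}\label{closing}
Put $\mathcal M_j=\sum_{|\gamma|\le j}\|\T\p^\gamma u\|_0$. The assumption $\Theta_K(\eps)\le\sigma$ gives $\mathcal M_r\le C$. By \eqref{transfer},
\begin{equation}\label{low}
\|\T\p^\beta u\|_s\le C\qquad(|\beta|\le r-s).
\end{equation}
We first show that $\mathcal M_{r+1}\le C$.

In a term \eqref{terms} at most one factor has $|\beta_i|>r-s$, because $2(r-s-1)>r$. Estimate that factor by $\mathcal M_r$, the other factors by \eqref{low}, and the coefficient by Lemma \ref{compose}. By \eqref{alg} we get $\|\T g_\gamma\|_0\le C$.

Let $v=\p^\beta u$ with $|\beta|=r-1$. Equation \eqref{prolong} and Proposition \ref{linear} give $\mathcal N(v)\le C$. Also $\|\T v\|_2\le C\mathcal M_{r+1}$ by \eqref{transfer}. By \eqref{van}, for every $\theta>0$,
\[
|\p_{x_l}p(x,\zeta)|\le C|\zeta|\sqrt{q(x,\zeta)}\le\theta|\zeta|^2+C_\theta q(x,\zeta).
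\]
Apply Lemma \ref{comp} to the coefficients $v_k$ with $k\ge1$; the term $k=0$ is a fixed constant. This yields
\[
\|P^{(l)}\T v\|_0\le C\theta\|\T v\|_2+C_\theta(\mathcal N(v)+1).
\]
By \eqref{lift}, the difference $\T P^{(l)}v-P^{(l)}\T v$ is a second order operator applied to $\T v$. Its coefficients have $\|\cdot\|_{s-2}$ seminorm $O(\eps)$, because $\bJ^{-1}$ and $\T\p_la^{ij}$ are controlled. Hence
\[
\|\T P^{(l)}v\|_0\le C(\theta+\eps)\mathcal M_{r+1}+C_\theta .
\]

Now apply Proposition \ref{linear} to $\p^\gamma u$ with $|\gamma|=r$. By \eqref{transfer} and \eqref{prolong},
\[
\mathcal M_{r+1}\le\mathcal M_r+C\sum_{|\gamma|=r}\mathcal N(\p^\gamma u)\le C(\theta+\eps)\mathcal M_{r+1}+C_\theta .
\]
Here $C$ does not depend on $\theta$, and $\mathcal M_{r+1}$ is finite. Taking $\theta$ and $\eps_0$ small gives $\mathcal M_{r+1}\le C$.

It remains to integrate in $t$. We have
\[
\p_t\T\p^\gamma u=\sum_j(\T Vx_j)(\T\p_j\p^\gamma u),
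\]
and $\|\chi^{-1/2}\T Vx_j\|_s\le C$ by Lemma \ref{compose}. By \eqref{alg} and \eqref{int},
\[
\|\T\p^\gamma u-\p^\gamma u\|_0\le C\eps\mathcal M_{r+1}\le C\eps\qquad(|\gamma|\le r).
\]
Since $m+3\le r-s$, the same argument with \eqref{low} gives
\[
\|\chi^{-1/2}(\T\p^\gamma u-\p^\gamma u)\|_s\le C\eps\qquad(|\gamma|\le m+2).
\]
The remaining components of $y$ are $x$ and $\xi$, and they are covered by Lemma \ref{compose}. Thus $\Theta_K(\eps)\le C_0\eps$.\qed

\subsection{Convergence}
Let $\eps_1=\min(\eps_0,\sigma/(2C_0))$. The continuous function $\Theta_K$ vanishes at $0$. By Proposition \ref{boot} it cannot take the value $\sigma$ on $(0,\eps_1]$. So $\Theta_K(\eps_1)\le\sigma$ for every $K$.

Let $K\to\infty$. The series $\bx$, $\mathbf u=\T u$ and $\T\p_ju$ are components of $\T y$. They therefore converge in $C^2(\overline N)$ for all \emph{complex} $t$ with $|t|\le\eps_1$. For fixed $\xi$, their sums satisfy
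\begin{equation}\label{closed}
d\mathbf u=\sum_j(\T\p_ju)\,d\bx_j\qquad\text{on }\{|t|<\eps_1\}\times B,
\end{equation}
where $d$ is the differential in $(t,x)$. Indeed, this holds as an identity of power series, by the chain rule.

\subsection{Analyticity}
We use the FBI criterion \cite[\S V.2]{BCH}. A compactly supported distribution $w$ is analytic near $0$ if there are $c,C>0$ such that
\[
\Big|\int e^{\lambda\phi(x)}w(x)\,dx\Big|\le Ce^{-c\lambda},\qquad\phi(z)=-iz\cdot\xi-\sum_j(z_j-x'_j)^2,
\]
for all $\lambda\ge1$, all $\xi\in S^{n-1}$ and all real $x'$ near $0$. Take $w=u$ on $B_{1/2}$ and $w=0$ elsewhere. Fix $\xi$, and let $|x'|<\frac18$.

By \eqref{closed}, the $n$-form $e^{\lambda\phi(\bx)}\mathbf u\,d\bx_1\wedge\dots\wedge d\bx_n$ is closed. Choose $\psi\in C_c^\infty(B_{1/2})$ with $0\le\psi\le1$ and $\psi=1$ on $B_{1/4}$, and let $0<\delta<\eps_1$. The integral of the form over $\{t=0,\ x\in B_{1/2}\}$ is the integral to be estimated. By Stokes' theorem it equals the integral over $\{t=-i\delta\psi(x),\ x\in B_{1/2}\}$.

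On this second contour, $\bx=x-i\delta\psi G_\xi+O(\delta^2\psi^2)$ uniformly in $\xi$. Since $\xi\cdot G_\xi=G$,
\[
\Re\phi(\bx)=-\delta\psi G-|x-x'|^2+O(\delta^2\psi^2).
\]
We have $G\ge c$ on $B_{1/2}\times S^{n-1}$. So for a small fixed $\delta$,
\[
\Re\phi(\bx)\le-\tfrac12c\delta\psi-|x-x'|^2\le-\min\big(\tfrac12c\delta,\tfrac1{64}\big).
\]
The other factors of the integrand are bounded uniformly in $\xi$ and $\lambda$. The criterion applies, and $u$ is analytic near $0$. This proves Theorem \ref{B}.\qed

\section{Proofs of Theorem \ref{A} and the corollaries}\label{s7}

In this section $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\Omega)$. Test functions are supported in fixed compact sets. We use Melin's inequality (\cite{Me}, \cite[Theorem 22.3.3]{H}) in the following form: if $q$ satisfies (S), then
\begin{equation}\label{melin}
\|w\|_{H^{1/2}}^2\le C\Big(\int\sum q^{ij}\p_iw\,\overline{\p_jw}+\|w\|^2\Big).
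\end{equation}
It applies because the subprincipal symbol of $-\sum\p_iq^{ij}\p_j$ is zero, while the positive trace of the Hamilton map of $q$ is strictly positive on $\Sigma$. The latter holds because the Hessian of $q$ is positive definite on the symplectic orthogonal of $T\Sigma$, which is a nonzero symplectic space.

Let $L$ be a properly supported classical pseudodifferential operator with principal symbol $|\xi|^{1/2}$.

\begin{proof}[Proof of Theorem \ref{A}]
Take $q=p$ in Theorem \ref{B}. Only \eqref{max} needs proof. Since $P$ has real coefficients, \eqref{melin} gives
\[
\|w\|_{H^{1/2}}^2\le-C\Re(Pw,w)+C'\|w\|^2 .
\]
Take $w=Lv$, and write $(PLv,Lv)=(Pv,L^*Lv)+(L^*[P,L]v,v)$. The second order operator $L^*[P,L]$ has a purely imaginary principal symbol, so its symmetric part has order one. Thus
\[
\|v\|_{H^1}^2\le C\big(\|Pv\|\,\|v\|_{H^1}+\|v\|_{H^{1/2}}^2\big).
\]
By interpolation, $\|v\|_{H^1}\le C(\|Pv\|+\|v\|)$. Since $P-Q$ has order one, \eqref{max} follows.
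\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Take $q=\sum X_j(x,\xi)^2$. The linearization has the form $P=\sum F^{ij}X_iX_j+\sum F^iX_i+F^0$, so $|p|\le Cq$. We recall the standard proof of \eqref{max}.

Let $\mathcal E(w)=\|w\|_{H^{1/2}}+\sum\|X_jw\|$. Integration by parts, the positivity hypothesis and \eqref{melin} give
\[
\mathcal E(w)^2\le C\big(|(Pw,w)|+\|w\|^2\big).
\]
If $D$ is a scalar operator of order $a$, then $[P,D]=\sum X_jD_j+D_0$ with $D_0,\dots,D_k$ of order $a$.

First take $D=L$ and $w=Lv$. Then
\[
\mathcal E(Lv)^2\le C\big(\|Pv\|\,\|v\|_{H^1}+\|v\|_{H^{1/2}}\mathcal E(Lv)\big),
\]
and hence $\|v\|_{H^1}\le C(\|Pv\|+\|v\|)$. Next take $D=X_l$ and $w=X_lv$. Then
\[
\mathcal E(X_lv)^2\le C\big(\|Pv\|+\|v\|_{H^1}\big)\mathcal E(X_lv).
\]
This bounds all the norms $\|X_jX_lv\|$. Since $Q-\sum X_j^2$ has order one, \eqref{max} holds, and Theorem \ref{B} applies.
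\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
A local minimizer is a weak solution of
\[
\sum_iX_i\big((\p_if)(\nabla_{\mathbb H}u)\big)=0 .
\]
By Capogna's regularity theory \cite{C1,C2}, weak solutions of this equation are smooth when $f$ is smooth and $cI\le D^2f\le CI$. Now apply Corollary \ref{c1}, with $F^{ij}=(\p_i\p_jf)(\nabla_{\mathbb H}u)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c3}]
After a unitary change of coordinates, write the hypersurface locally as $\varrho=u(x)-x_{2k+2}=0$, with $x\in\R^{2k+1}$ and positive Levi form. Choose an orthonormal frame $W_1,\dots,W_k$ of its $(1,0)$ tangent bundle that depends analytically on $Du$. Let $W_a'$ be the projection of $W_a$ to $\C\otimes\R^{2k+1}$. The Levi matrix is
\[
\ell_{ab}=|\p\varrho|^{-1}D^2u(W_a',\overline{W_b'}).
\]
The equation is $\sigma_j(\ell)=g(x,u,Du)$, where $\sigma_j$ is the $j$-th elementary symmetric function and $g$ is analytic. It has the form \eqref{eq}, and
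\[
p(x,\xi)=|\p\varrho|^{-1}\sum_{a,b}\frac{\p\sigma_j}{\p\ell_{ab}}\,\xi(W'_a)\,\overline{\xi(W'_b)} .
\]
The matrix $(\p\sigma_j/\p\ell_{ab})$ is positive definite when $\ell$ is. So $p$ is comparable to $\sum|\xi(W_a')|^2$. By strict pseudoconvexity, the real and imaginary parts of the $W_a'$ form a frame of a smooth contact distribution. Thus (S) holds, and Theorem \ref{A} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c4}]
Here $p$ is the quadratic form of the cofactor matrix of $D^2u$. It is positive definite where $\varphi\ne0$. Near a point of $\{\varphi=0\}$, the least eigenvalue of $D^2u$ is simple and comparable to $\varphi^2$, and the other eigenvalues are bounded away from zero. Let $e(x)$ be a smooth unit eigenvector for the least eigenvalue. Then $p$ is comparable to $(e\cdot\xi)^2+\varphi^2|\xi|^2$.

By hypothesis $e$ is transverse to $\{\varphi=0\}$. So $\{e\cdot\xi,\varphi\}=e\cdot\p_x\varphi\ne0$ there. Thus (S) holds, and Theorem \ref{A} applies.
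\end{proof}

\end{document}
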